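\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\s}{\mathscr}
\newcommand{\sO}{\mathscr O}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Property $(N_p)$ on abelian surfaces: a complete Reider-type criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p$ we determine all ample line bundles $L$ on complex abelian surfaces that satisfy property $(N_p)$. Apart from the classical exception of type $(2,4)$ for $p=0$, they are those with $(L^2)\geq 6p+14$ that have no decomposition $L\equiv A+B$ into nonzero effective divisors with $(A\cdot B)\leq p+2$. This completes the criterion of K\"uronya and Lozovanu, which applies when $(L^2)\geq 5(p+2)^2$.
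\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
An ample line bundle $L$ on a projective variety $X$ satisfies \emph{property $(N_p)$} if the Koszul groups $K_{i,q}(X,L)$ vanish for $i\leq p$ and $q\geq 2$. Thus $(N_0)$ is projective normality, $(N_1)$ adds that quadrics generate the homogeneous ideal, and each further property makes one more step of the resolution linear.

Let $X$ be an abelian surface. Building on \cite{LPP}, K\"uronya and Lozovanu \cite{KL} proved that if $(L^2)\geq 5(p+2)^2$, then $(N_p)$ holds exactly when $X$ has no elliptic curve of degree at most $p+2$. Ito \cite{I1} weakened the hypothesis to $(L^2)>4(p+2)^2$. Using Caucci's criterion \cite{Ca}, Ito \cite{I2} and Rojas \cite{Ro} went further for general surfaces of type $(1,d)$; Rojas obtains $(N_p)$ for $p\geq1$ and $d>(p+2)^2$ in Picard rank one. These bounds are all quadratic in $p$, whereas Gross and Popescu \cite{GP} conjectured that $d\geq 2p+8\geq10$ suffices for a general surface.

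For $p=0$ the full answer is classical. By work of Koizumi, Ohbuchi, Lazarsfeld and Fuentes Garc\'ia, a very ample $L$ is projectively normal if and only if its type is not $(1,5)$, $(1,6)$ or $(2,4)$; see \cite[Theorem 4.1]{A1}.

\subsection{Description of the main result}
We give the full answer for all $p$, with no assumption on the surface, the type or the degree.

\begin{theorem}\label{main}
Let $p\geq0$, and let $L$ be an ample line bundle on a complex abelian surface $X$. If $p=0$, assume that $L$ is not of type $(2,4)$. The following are equivalent.
\begin{enumerate}
\item $(L^2)\geq 6p+14$, and $(A\cdot B)\geq p+3$ whenever $L\equiv A+B$ with $A,B$ nonzero effective divisors.
\item $L$ satisfies property $(N_p)$.
\end{enumerate}
\end{theorem}

The proof also shows that for $p\geq1$ and $(L^2)\geq6p+14$, property $(N_p)$ is equivalent to $(p+1)$-very ampleness.

\subsection{Consequences}
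We can now say how far the criterion of \cite{KL} extends unchanged.

\begin{corollary}
Let $p\geq1$ and $(L^2)>\max\{6(p+2),\frac12(p+4)^2\}$. Then $L$ satisfies $(N_p)$ if and only if $X$ contains no elliptic curve $C$ with $(L\cdot C)\leq p+2$.
\end{corollary}

Indeed, such a curve gives a decomposition $C+(L-C)$ violating (1). Conversely, let $L\equiv A+B$ with $(A\cdot B)\leq p+2$. If $(A^2),(B^2)\geq2$, the Hodge index theorem gives $(L^2)\leq\frac12(p+4)^2$. So one summand is numerically a multiple of an elliptic curve, of degree at most $p+2$. The bound is optimal for every even $p$: on surfaces of Picard rank one, take $L$ of type $(1,3p+6)$ or $(\frac p2+2,\frac p2+2)$.

\begin{corollary}
\begin{enumerate}
\item If $X$ has Picard rank one and $L$ has type $(1,d)$, then $(N_p)$ holds if and only if $d\geq3p+7$. In particular the bound conjectured in \cite{GP} fails for all $p\geq2$.
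\item If $\Theta$ is an irreducible principal polarization and $a\geq4$, then $a\Theta$ satisfies $(N_p)$ if and only if $p\leq 2a-5$.
\end{enumerate}
\end{corollary}

In (2), the least value of $(A\cdot B)$ is $2a-2$, again by the Hodge index theorem.

\subsection{Sketch of the proof}
Put $n=p+2$ and $m=h^0(L)-n$. On the Hilbert scheme $X^{[k]}$ we take the $n$-th exterior power of the kernel of $H^0(L)\otimes\sO\to L^{[k]}$, and we let $C_k$ be the cohomology of its dual. The group $K_{p,2}$ is visible for $k=1$, but we use all $k$ at once. Adding points makes $\bigoplus_kC_k$ a module whose derived generators occur for $k\leq n$. There is also a symmetry $k\leftrightarrow m-k$, up to an error supported on the locus of linearly dependent subschemes. When $h^0(L)>3n$ and the error vanishes in low degrees, the two structures together force $K_{p,2}=0$.

The error is harmless where that locus has the expected codimension. Decompositions with $(A\cdot B)=p+3$ or $p+4$ create larger components. To reach the exact criterion we stratify these by projective bundles and show that their local cohomology vanishes. For $h^0(L)\leq3n$, the obstruction to $(N_p)$ is the middle cohomology of a line bundle of negative square on a generalized Kummer variety.

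Studying syzygies on Hilbert schemes is Voisin's idea \cite{Vo}; see also \cite{A2}. We use Haiman's theorems \cite{H1,H2} and the recursion of \cite{EGL}. The filtration in Lemma~\ref{koszul} is related to Scala's \cite{S2}. Lemma~\ref{dimension} adapts arguments of Lazarsfeld \cite{La} and Mumford \cite{Mum}, and the last step of \S\ref{reduction} is the restriction technique of \cite{EGHP}.

\subsection{Notation and terminology}
We write $V=H^0(X,L)$, $d=\dim V=(L^2)/2$, $n=p+2$ and $m=d-n$. Let $\kappa(L)$ be the least value of $(A\cdot B)$ over the decompositions in Theorem~\ref{main}, or $\infty$ if there is none. Condition (1) then reads
\[ d>3n\qquad\text{and}\qquad\kappa(L)>n .\]
We use freely that an integral class on $X$ is nef if and only if it contains an effective divisor.

The Hilbert--Chow morphism is $\rho\colon X^{[k]}\to X^{(k)}$. Its fibre over $kx$ has dimension $k-1$. The universal ideal sheaf is $\s I_k$, the line bundle induced by $L^{\boxtimes k}$ is $L_k$, and $\det\sO^{[k]}=\sO(-\delta)$. We set $N_k=\det L^{[k]}=L_k(-\delta)$ and $\Lambda_k=L_k(-2\delta)$. Finally,
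\[\Sigma_k=\{Z\in X^{[k]}\mid H^1(L\otimes I_Z)\neq0\}.\]
A complex is \emph{built from} given objects if it is a finite iterated extension of them in the derived category.

\subsection{Organization of the paper}
Section 2 constructs the module and the symmetry. Section 3 proves $(1)\Rightarrow(2)$, and Section 4 proves the converse.

\section{Hilbert schemes and syzygy complexes}

In this section $L$ is globally generated and $2\leq n\leq d$.

\subsection{Tautological complexes}
Let $\phi$ and $\psi$ be the projections from the nested Hilbert scheme $X^{[k-1,k]}$ to $X^{[k-1]}$ and $X^{[k]}$. Let $\ell$ be the kernel of $\psi^*\sO^{[k]}\to\phi^*\sO^{[k-1]}$, and $\s P_k$ the Procesi bundle, which has $\sO$ as a summand. We use the following facts. The last two are due to Haiman \cite[\S3.8]{H1}, \cite{H2}; see \cite{S1} for the passage from the plane to any smooth surface.
\begin{enumerate}
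\item[(H1)] $X^{[k-1,k]}=\PP(\s I_{k-1})$ is smooth, with $\sO(1)=\ell$ \cite{EGL}. Hence, by the Koszul complex of a two-term resolution of $\s I_{k-1}$, the derived direct image of $\ell^s$ on $X^{[k-1]}\times X$ is the derived symmetric power $S^s\s I_{k-1}$, for $s\geq0$.
\item[(H2)] $R\psi_*\phi^*\s P_{k-1}=\s P_k$ and $R\psi_*\sO=\sO^{[k]}$.
\item[(H3)] $R^i\rho_*(\s P_k\otimes(\sO^{[k]})^{\otimes j})=0$ for $i>0$. Over an affine open set $\operatorname{Spec}A\subset X$, the sections of $(\sO^{[k]})^{\otimes j}$ form the coordinate ring $R_k$ of the reduced scheme
\[\{(y_1,\dots,y_j;\zeta)\in(\operatorname{Spec}A)^j\times(\operatorname{Spec}A)^{(k)}\mid y_i\in\zeta\text{ for all }i\}.\]
\end{enumerate}

Let $\s K_k=[V\otimes\sO\to L^{[k]}]$, in degrees $0,1$. Its exterior power $\wedge^a\s K_k$ has the term $\wedge^{a-i}V\otimes S^iL^{[k]}$ in degree $i$. Define
\[\s W_k=(\wedge^n\s K_k)^\vee,\qquad C^j_k=H^j(X^{[k]},\s W_k),\qquad D^j_k=H^j(X^{[k]},N_k\otimes\wedge^{m-k}\s K_k),\]
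the last for $0\leq k\leq m$. The map $\wedge^nV^*\cong\wedge^mV\to N_k\otimes\wedge^{m-k}V$ gives a morphism $\s W_k\to N_k\otimes\wedge^{m-k}\s K_k$, which is a quasi-isomorphism off $\Sigma_k$. Therefore
\begin{equation}\label{compare}
C^j_k\to D^j_k\ \text{ is bijective if }\Sigma_k=\varnothing,\text{ and injective if }H^j_{\Sigma_k}(\s W_k)=0 .
\end{equation}
Since $\s W_k$ consists of vector bundles in degrees $\geq-n$, every locally closed $Y\subset X^{[k]}$ satisfies
\begin{equation}\label{depth}
H^j_Y(\s W_k)=0\quad\text{if }\codim Y>n+j .
\end{equation}

\subsection{Adding points}
Put $\s R^j_k=\rho_*S^jL^{[k]}$. Pullback along $(y;\zeta,\zeta')\mapsto(y;\zeta+\zeta')$ defines coassociative \emph{restriction maps} $\s R^j_k\to\s R^j_{k-i}\boxtimes\sO_{X^{(i)}}$. Here we omit finite direct images to $X^{(k)}$. These maps give a Koszul complex $\s C^j_k$ on $X^{(k)}$, whose term in degree $i$ is the $\mathfrak S_i$-alternating part of $\s R^j_{k-i}\boxtimes\sO_{X^i}$.

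\begin{lemma}\label{koszul}
The complex $\s C^j_k$ is exact for $k>j$, and $\s C^k_k$ is a resolution of $\rho_*\Lambda_k$.
\end{lemma}

\begin{proof}
Work over $\operatorname{Spec}A$, with $L$ trivial. For $j=0$ we have the usual Koszul complex of $\operatorname{Sym}A$, and the case $k=j=1$ is clear. So let $j\geq1$ and $k\geq\max\{2,j\}$. If $k=j$, the kernel of the first differential consists of the functions, symmetric in $y$, that vanish on every component except $\{\zeta=\sum y_i\}$. These are the symmetric functions of $y$ vanishing on the diagonals, that is, the sections of $\Lambda_k$.

We first treat the right end of the complex. Let $F^aR_k$ be the kernel of $R_k\to R_{a-1}\otimes S^{k-a+1}A$. We claim that the injections
\[R_k/F^2R_k\to R_1\otimes S^{k-1}A,\qquad F^2R_k/F^3R_k\to F^2R_2\otimes S^{k-2}A\]
are onto. Power sums generate symmetric functions, so $(y_1,\zeta')\mapsto(y_1,y_1+\zeta')$ is a closed embedding. This proves the first assertion. It also shows that $R_2$ is a quotient of $A^{\otimes j}\otimes A$, so that the ideal $F^2R_2$ is generated by the differences $g=a(y_i)-a(y_1)$ with $a\in A$. Let $h\in R_2\otimes S^{k-2}A$. Where $g\neq0$ we have $\zeta=y_1+y_i$, and there $h$ agrees with the restriction of some $\tilde h\in R_k$, again by power sums. So $gh$ is the image of $g\tilde h\in F^2R_k$, which proves the claim.

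The Koszul complexes of these two quotients are $R_1\otimes\s C^0_{k-1}$ and $F^2R_2\otimes\s C^0_{k-2}$, while that of $F^3$ stops in degree $k-3$. Taking $\mathfrak S_j$-invariants, we obtain the lemma for $k=2$, and exactness in degrees $\geq k-2$ for $k\geq3$.

For the other degrees we use induction on $k$. If $k=j$, add $\rho_*\Lambda_k$ in degree $-1$. Near a sum of disjoint cycles of degrees $k'$ and $k''$, the complex $\s C^j_k$ is \'etale locally $\bigoplus_{j'+j''=j}\s C^{j'}_{k'}\boxtimes\s C^{j''}_{k''}$. So the cohomology of the augmented complex is supported on the small diagonal. The preimage of this diagonal in $X^{[k-i]}\times X^i$ has codimension at least $k-1$. By (H3), the local cohomology of each term along the diagonal therefore vanishes in degrees $<k-1$. The augmented complex starts in degree $\geq-1$, so it is exact in degrees $<k-2$.
\end{proof}

\begin{lemma}\label{bounded}
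There is a constant $c$ such that $C^j_k=0$ for all $j>c$ and all $k$.
\end{lemma}

\begin{proof}
We claim that for $i\geq1$ and $\s F\in D^b(X^i)$, the complex $R\Gamma(X^{[k]}\times X^i,\s I_k^{\boxtimes i}\otimes\s F)$ lives in degrees $\geq2k-c(\s F)$. The lemma follows by Serre duality, as $\wedge^n\s K_k$ is a summand of the direct image of $(L\otimes\s I_k)^{\boxtimes n}$.

For $i=1$, push forward to $X$. The structure sheaves of $X^{[k]}\times X$ and of the universal subscheme give the surjection $S^kH^*(\sO_X)\to S^{k-1}H^*(\sO_X)$ of graded symmetric powers. Its kernel $S^k(H^1\oplus H^2)$ lives in degrees $\geq2k-2$.

For $i>1$, resolve one factor $\s I_k$ by these two structure sheaves. The first is covered by induction. The second gives the cohomology of $\psi^*\s I_k^{\boxtimes(i-1)}\otimes\s F$ on $X^{[k-1,k]}\times X^{i-1}$. Expand this using
\[0\to\psi^*\s I_k\to\phi^*\s I_{k-1}\to\ell\otimes\sO_\Delta\to0,\]
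where $\Delta$ is the graph of the residual point. By (H1), each of the resulting $2^{i-1}$ terms is a summand of $R\Gamma(\s I_{k-1}^{\boxtimes(i-1)}\otimes\s F')$, for some $\s F'\in D^b(X^{i-1})$ independent of $k$. Induction applies again.
\end{proof}

Fix a finite affine cover of $X$. We compute the cohomology of a sheaf on $X^{(k)}$ by the $\mathfrak S_k$-invariants in the $k$-fold \v Cech complex of its pullback to $X^k$. Let $\mathbf C_k$ be the dual of this complex for $\rho_*\wedge^n\s K_k$, shifted by $[-2k]$. By (H3) and Serre duality, $H^j(\mathbf C_k)=C^j_k$. The restriction maps make $\mathbf C=\bigoplus_k\mathbf C_k$ a differential graded module over the graded symmetric algebra of $\check C(\sO_X)^*[-2]$. After choosing cocycles, it is a differential graded module over
\[S=\operatorname{Sym}H^*(\sO_X)=\CC[e,w]\otimes\wedge U,\qquad U=H^1(\sO_X).\]
We call $j$ the \emph{degree} and $k$ the \emph{level}. The generators $e,U,w$ have degrees $0,1,2$ and level $1$.

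Choose a minimal free model of $\mathbf C$, constructed level by level. This is a quasi-isomorphism $(S\otimes G,\partial)\to\mathbf C$, where $G=\bigoplus G^j_k$ is the cohomology of $\mathbf C\otimes^{\mathbf L}_S\CC$ and $\partial G\subset S_+\otimes G$. Let $\mathbf Q=\CC[w]\otimes\wedge U\otimes G$ be its quotient by $e$, with cohomology $Q^j_k$. There is a long exact sequence
\begin{equation}\label{les}
Q^{j-1}_k\to C^j_{k-1}\xrightarrow{\ e\ }C^j_k\to Q^j_k\to C^{j+1}_{k-1}.
\end{equation}

\begin{proposition}\label{model}
\begin{enumerate}
\item $G_k=0$ for $k>n$, and $G^j_n=H^{n-j}(X^{[n]},\Lambda_n)^*$.
\item $G_0=\wedge^nV^*$, in degree $0$, and $G^0_1=K_{n-2,2}(X,L)^*$.
\item $G^j_n$ embeds in $\bigoplus_{a\geq1}G^{j+1-2a}_{n-a}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Compute $\mathbf C\otimes^{\mathbf L}_S\CC$ with the Koszul resolution of $\CC$. Then $G^j_k$ is dual to $H^{2k-j}$ of the total complex formed by the $\wedge^{n-i}V\otimes\s C^i_k[-i]$, for $0\leq i\leq n$. So (1) follows from Lemma~\ref{koszul}. For $k=1$ this total complex is quasi-isomorphic to
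\[[\wedge^nM\to\wedge^nV\otimes\sO_X]\simeq\wedge^{n-1}M\otimes L[-1],\qquad M=\ker(V\otimes\sO_X\to L).\]
Since $K_{n-2,2}=H^1(\wedge^{n-1}M\otimes L)$, we get (2).

By Lemma~\ref{bounded}, $w$ is locally nilpotent on $H^*(\mathbf C)$. The complex $\mathbf C\otimes_S^{\mathbf L}\CC[w]\simeq\CC[w]\otimes G$ is an increasing union of complexes built from shifts of $\mathbf C$, so $w$ is locally nilpotent on its cohomology too. Suppose that $0\neq g\in G_n$ is a cycle in it. Boundaries have no component in $\CC[w]\otimes G_n$, so all classes $w^ag$ are nonzero, a contradiction. Thus the differential of $\CC[w]\otimes G$ is injective on $G_n$, which is (3).
\end{proof}

\subsection{A symmetry}

\begin{proposition}\label{symmetry}
\begin{enumerate}
\item $\dim D^j_k=\dim D^j_{m-k}$.
\item If $\Sigma_{k-1}=\varnothing$ and $2k\leq m+1$, then $e\colon C^j_{k-1}\to C^j_k$ is injective for all $j$.
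\end{enumerate}
\end{proposition}

\begin{proof}
On the Hilbert scheme of $\operatorname{Spec}A$, let $I_k=\ker(A\otimes\sO\to\sO^{[k]})$. We claim that $\s P_k(-\delta)\otimes\wedge^aI_k$ has no higher cohomology. For $a=0$ this is (H3). For $a>0$, the sequence $0\to\psi^*I_{k+1}\to\phi^*I_k\to\ell\to0$ and (H1) show that the split injection $\wedge^aI_k\to I_k\otimes\wedge^{a-1}I_k$ factors through $R\phi_*(\ell\otimes\psi^*\wedge^{a-1}I_{k+1})$. By (H2), the cohomology in question is then a summand of that of $\s P_{k+1}(-\delta)\otimes\wedge^{a-1}I_{k+1}$. The claim follows by induction on $a$.

Now take $a=m-k$. By the claim, the $\mathfrak S_a$-alternating part of $N_k\otimes(L\otimes\s I_k)^{\boxtimes a}$ has no higher direct images on $X^{(m)}$. Its direct image $\s J_k$ consists of the local sections of $L^{\boxtimes m}$ that are alternating under $\mathfrak S_k\times\mathfrak S_a$ and vanish on all diagonals. Let $J$ be the ideal of the union of the diagonals of $X^m$. Then
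\[D^j_k=T^{\mathfrak S_k\times\mathfrak S_{m-k}},\qquad\text{where }T=H^j(X^m,J\otimes L^{\boxtimes m})\otimes\mathrm{sgn}.\]
This proves (1).

Transposing the restriction map shows that $e$ is, up to a nonzero constant, the composite of $\phi^*$, the map $\phi^*\s W_{k-1}\to\psi^*\s W_k$, and the trace $\sO^{[k]}\to\sO$. If $\Sigma_{k-1}=\varnothing$, then $\s W_{k-1}$ is the vector bundle $N_{k-1}\otimes\wedge^{a+1}\s K_{k-1}$. The induced morphism $\phi^*\s W_{k-1}\to\psi^*(N_k\otimes\wedge^a\s K_k)$ is determined at the generic point, since its target starts in degree $0$ with a torsion-free cohomology sheaf. Hence, up to a nonzero constant, it is the morphism that sets one of the $a+1$ auxiliary points equal to the residual point.

Described in this way, all three maps come from maps of sheaves over $X^{(m)}$. Their composite $\s J_{k-1}\to\s J_k$ is antisymmetrization under $\mathfrak S_k$, as one sees at the generic point. So $C^j_{k-1}\to C^j_k\to D^j_k$ is a nonzero multiple of the averaging map
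\[T^{\mathfrak S_{k-1}\times\mathfrak S_{m-k+1}}\to T^{\mathfrak S_k\times\mathfrak S_{m-k}}.\]
This is injective for $2k\leq m+1$, because the inclusion matrix of $(k-1)$-subsets in $k$-subsets of $\{1,\dots,m\}$ then has rank $\binom m{k-1}$.
\end{proof}

\begin{corollary}\label{degrees}
If $\Sigma_{n-1}=\varnothing$ and $m\geq2n-3$, then $G^j=0$ for $j<0$, $G^0_n=0$, and $G^1_n$ embeds in $G^0_{n-1}$.
\end{corollary}

\begin{proof}
For $k\leq n-1$ the complex $\s W_k$ is a vector bundle. So \eqref{les} and Proposition~\ref{symmetry} give $Q^j_k=0$ for $j<0$. A generator of negative degree and least possible level defines a nonzero class in the cohomology of $\mathbf Q$. Hence there is none of level $\leq n-1$. Now apply Proposition~\ref{model}(3).
\end{proof}

\section{Property $(N_p)$ in the absence of small decompositions}

\subsection{Reduction to local cohomology}\label{reduction}
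The geometric input for the direct implication is the following.

\begin{theorem}\label{local}
Let $n\geq3$, $d>3n$ and $\kappa(L)>n$. If $j\in\{0,1,2\}$ and $k=m-j$, then $H^j_{\Sigma_k}(\s W_k)=0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}, $(1)\Rightarrow(2)$]
Lemma~\ref{dimension} below, applied to a point, gives $\Sigma_k=\varnothing$ for $k\leq n$. In particular $L$ is very ample, and the case $p=0$ is the classical result quoted in the introduction. Let $n\geq3$. For $i\leq p$ and $q\geq3$, the group $K_{i,q}=H^2(\wedge^{i+2}M\otimes L^{q-2})$ is dual to $H^0(\wedge^{d-3-i}M\otimes L^{3-q})=0$. By induction on $p$, it remains to prove that $G^0_1=0$.

By Corollary~\ref{degrees}, every element of $\mathbf Q$ of degree $\leq2$ has level $\leq n+1$. So $e\colon C^j_{k-1}\to C^j_k$ is injective for $j\leq3$ and $k\geq n+2$. It is also injective for $k\leq n+1$, by Proposition~\ref{symmetry}, because $m\geq2n+1$. Thus $\dim C^j_k=\sum_{i\leq k}\dim Q^j_i$ for $j\leq2$. On the other hand, Theorem~\ref{local} and \eqref{compare} give
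\[\dim C^j_{m-j}\leq\dim D^j_{m-j}=\dim D^j_j=\dim C^j_j\qquad(0\leq j\leq 2).\]
As $m-2\geq n+1$, we conclude that
\begin{equation}\label{linear}
Q^j_k=0\quad\text{for }j\leq2\text{ and }k>j .
\end{equation}

Let $0\neq u\in U$, and let $\bar Q^j_k$ be the cohomology of $\mathbf Q/u\mathbf Q$. For fixed $j$ it vanishes when $k\gg0$. Since $\mathbf Q$ is free over $\CC[u]/(u^2)$, there is a long exact sequence
\[\bar Q^{j-1}_{k-1}\xrightarrow{u}Q^j_k\to\bar Q^j_k\to\bar Q^j_{k-1}\xrightarrow{u}Q^{j+1}_k .\]
By \eqref{linear} and descending induction on $k$, we get $\bar Q^j_k=0$ for $j\leq1$ and $k>j$. It follows that $0\to Q^0_0\xrightarrow{u}Q^1_1\xrightarrow{u}Q^2_2$ is exact. Letting $u$ vary gives an exact sequence on $\PP^1$,
\[0\to Q^0_0\otimes\sO(-3)\to Q^1_1\otimes\sO(-2)\to Q^2_2\otimes\sO(-1).\]
The cokernel of the first map has no sections, so that map is injective on $H^1$. This says that the multiplication $U\otimes Q^0_0\to Q^1_1$ is injective. Finally, level $1$ of $\mathbf Q$ gives an exact sequence $Q^0_1\to G^0_1\to U\otimes Q^0_0\to Q^1_1$. Since $Q^0_1=0$, we obtain $G^0_1=0$.
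\end{proof}

\subsection{Large families of dependent subschemes}
The next lemma holds for every ample $L$.

\begin{lemma}\label{dimension}
Let $Y\subset\Sigma_k$ be irreducible and locally closed, of codimension $c\leq d-k$ in $X^{[k]}$. Then there are $Z\in Y$ and an effective divisor $\Gamma\neq0$ such that $L-\Gamma$ is effective and
\[(L\cdot\Gamma)\leq d,\qquad\Gamma\cdot(L-\Gamma)\leq\min\{c,k\},\qquad\Hom(L\otimes I_Z,\omega_\Gamma)\neq0 .\]
\end{lemma}

\begin{proof}
Let $Z\in Y$ be general, and put $\s F=L\otimes I_Z$ and $h=h^1(\s F)$. A nonzero $\alpha\in\Ext^1(\s F,\sO)$ defines an extension $0\to\sO\to\s G\to\s F\to0$.

We first show that $\s G$ is not simple. The translates of the sheaves parametrized by $Y$ form a subvariety of codimension $c$ in the moduli space $\Pic^L(X)\times X^{[k]}$, and $h^0$ is generically constant on it. So the image of the map $H^0(\s F)\to\Ext^1(\s F,\s F)$, $s\mapsto s\alpha$, is orthogonal to its tangent space under Serre duality. The kernel of this map thus has dimension at least $d-k+h-c\geq h$. Hence $\dim\Hom(\s G,\s F)\geq h+1$. If $f\colon\s G\to\s F$ restricts to $s$ on $\sO$, then $\alpha s=\pm\operatorname{tr}(s\alpha)=0$. So the obstruction $\alpha f$ to lifting $f$ to an endomorphism of $\s G$ lies in $\Ext^1(\s F,\sO)/\CC\alpha$, which has dimension $h-1$. Therefore $\dim\operatorname{End}(\s G)\geq2$.

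An endomorphism of rank one now gives
\[0\to B\otimes I_\eta\to\s G\to A\otimes I_\xi\to0,\qquad A+B=L,\qquad k=(A\cdot B)+|\xi|+|\eta|,\]
where either $B-A$ is effective or the sequence splits. In the split case we order the summands so that $(L\cdot A)\leq(L\cdot B)$. Since $\alpha\neq0$, in both cases $\sO\to A\otimes I_\xi$ is nonzero, its divisor $\Gamma$ is nonzero, and $B$ is effective. We obtain
\[0\to\s A\to\s F\to\s T\to0,\qquad\s A=B\otimes I_\eta,\qquad\s T=(A\otimes I_\xi)/\sO\subset\omega_\Gamma .\]

It remains to arrange that $(A\cdot B)\leq c$. These data lie in countably many families, so one family $Y'$, which we take smooth, dominates $Y$. Consider the map $Y'\to\Pic^A(X)\times X^{[|\xi|]}\times X^{[|\eta|]}$, whose target has dimension $2k-2(A\cdot B)+2$. In $CH_0(X)$ we have $Z=A\cdot B+\xi+\eta$. By Mumford's theorem \cite{Mum}, fibrewise rationally equivalent families of zero-cycles induce the same $2$-form. So on $Y'$ the symplectic form of $X^{[k]}$ is pulled back from this target. Its generic rank is even and at least $2k-2c$. If the map is not dominant, we get $c\geq(A\cdot B)$.

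If it is dominant, then $A,\xi,\eta$ are general. Hence $A$ and $B$ are ample and $H^0(A-B)=0$, so $\Hom(B,\omega_\Gamma)=0$. The curves $\Gamma\in|A|$ through $\xi$ and through exactly $i$ points of $\eta$ move in dimension at most $\chi(A)-1-|\xi|-i$. For such a curve $\dim\Hom(\s A,\s T)\leq i$, and Riemann--Roch gives
\[\dim\Ext^1(\s T,\s A)\leq(A\cdot B)-\chi(A)+|\xi|+i .\]
So for fixed $A,\xi,\eta$, the scheme $Z$ moves in dimension at most $(A\cdot B)-2$. Thus $\dim Y\leq2k-(A\cdot B)$.
\end{proof}

\subsection{Special curves}
For the rest of this section we assume the hypotheses of Theorem~\ref{local}. Call an effective divisor $\Gamma\neq0$ \emph{special} if $(L\cdot\Gamma)\leq d$ and $\kappa:=\Gamma\cdot(L-\Gamma)\leq n+2$. Then $L-2\Gamma$ is nef, since its square is $2(d-2\kappa)\geq0$. Hence $\kappa=n+\epsilon$ with $\epsilon\in\{1,2\}$. Put $\chi=(\Gamma^2)/2$.

We identify numerical classes with Hermitian matrices, in a basis where $L=1$ and $\Gamma=\gamma=\operatorname{diag}(\gamma_1,\gamma_2)$. Thus $d(\gamma_1+\gamma_2)=\kappa+2\chi$ and $d\gamma_1\gamma_2=\chi$. When $L-2\Gamma$ is ample we put $\beta=2\gamma(1-2\gamma)^{-1}$.

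\begin{lemma}\label{special}
Let $\Gamma$ be special.
\begin{enumerate}
\item $3\chi\leq n-4+2\epsilon$. In particular $\kappa\geq2\chi+3$.
\item $\Gamma$ is integral.
\item If $\Gamma'$ is special, with invariants $\kappa'$ and $\chi'\leq\chi$, then $(\Gamma\cdot\Gamma')+\chi'\leq\kappa+\kappa'-n-4$.
\item If $\chi\geq\epsilon$, then $L-2\Gamma$ and $d\gamma-3\chi-(\chi-\epsilon)\beta$ are ample. If moreover $\epsilon=1$, then $L-3\Gamma$ is ample.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Hodge index theorem gives $\kappa^2\geq4\chi(d-\kappa-\chi)$. The right side increases with $\chi$ in the range $2\chi\leq d-\kappa$ where we are. If (1) fails, we deduce $9(n+1)^2\geq4(n-1)(5n+1)$ for $\epsilon=1$, and $9(n+2)^2\geq4(n+1)(5n-4)$ for $\epsilon=2$. So $(n,\epsilon)$ is $(3,1)$, $(3,2)$ or $(4,2)$. As $\chi$ is an integer, the only solution is $n=3$, $\epsilon=\chi=2$, $d=10$. But then $2\Gamma\cdot(L-2\Gamma)=2<\kappa(L)$.

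(2) If $\Gamma=\Gamma_1+\Gamma_2$ with $\Gamma_i$ nonzero and effective, then
\[\sum_i\Gamma_i\cdot(L-\Gamma_i)=\kappa+2\chi-(\Gamma_1^2)-(\Gamma_2^2)\leq2\kappa-3<2n+2,\]
contrary to $\kappa(L)>n$.

(3) We have $(\kappa+2\chi)^2<(3n+1)(n-3+2\epsilon+\chi)$. Indeed, by convexity it suffices to check this at $\chi=0$ and at $3\chi=n-4+2\epsilon$. There it says that $n^2-2n-1$ and $11n^2-23n-16$ are positive for $\epsilon=1$, and that $2n^2-3$ and $11n^2-21n-27$ are positive for $\epsilon=2$. The Hodge index theorem for $\Gamma+\Gamma'$ now gives
\[(\Gamma\cdot\Gamma')+\chi+\chi'\leq\frac{(L\cdot\Gamma)^2+(L\cdot\Gamma')^2}{2d}<\kappa+\kappa'-n-3+\frac{\chi+\chi'}2 .\]

(4) By (1) we have $n\geq5$, so $d>2\kappa$ and $L-2\Gamma$ is ample. The numbers $y_i=d\gamma_i-2\chi$ have sum $\kappa-2\chi\geq3$ and product $\chi(d-2\kappa)>0$. If $\epsilon=2$, then also $(y_1-1)(y_2-1)\geq n-3>0$. Hence $y_i>\epsilon-1$. A direct computation gives
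\[d(1-2\gamma_1)(1-3\gamma_2)=d-3\kappa+2\chi+y_1,\]
which is positive if $\epsilon=1$. It also shows that the first eigenvalue of $d\gamma-3\chi-(\chi-\epsilon)\beta$ is
\[\frac{\gamma_1}{1-2\gamma_1}\,(d-3n-\epsilon+y_1)>0 .\]
The same holds with the indices exchanged.
\end{proof}

Special curves fall into finitely many numerical classes, and the curves in one class form a family of dimension $\chi+1$.

\subsection{Vanishing along the excess components}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $\tilde Y$ be the projective variety of pairs $(Z,\Gamma)$ with $Z\in X^{[k]}$, $\Gamma$ special and $\Hom(L\otimes I_Z,\omega_\Gamma)\neq0$. Its image $Y\subset X^{[k]}$ lies in $\Sigma_k$. By Lemma~\ref{dimension}, $\Sigma_k\setminus Y$ has codimension greater than $d-k=n+j$. By \eqref{depth}, it suffices to prove that $H^i_Y(\s W_k)=0$ for $i\leq2$. We do this one stratum at a time, ignoring strata of codimension $\geq n+3$.

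\smallskip\noindent\textit{Step 1: the strata.}
A point $(Z,\Gamma)\in\tilde Y$ has a residual sequence
\begin{equation}\label{residual}
0\to\s A\to L\otimes I_Z\to\s T\to0,\qquad\s A=L(-\Gamma)\otimes I_\eta,\qquad\s T=L\otimes I_{Z\cap\Gamma/\Gamma}.
\end{equation}
Since $\Gamma$ is integral, $\s T$ embeds in $\omega_\Gamma$. Its colength $t$ is upper semicontinuous on $\tilde Y$, and $|\eta|=k-\kappa-t$. Fix $t$ and the class of $\Gamma$. The Hilbert scheme of $t$ points on an integral locally planar curve has dimension $t$. So the pairs $(\s T,\eta)$ form a variety $B_t$ of dimension at most $\chi+1+t+2|\eta|$. The schemes $Z$ over a given pair form the open subset of $\PP\Ext^1(\s T,\s A)$ where the extension is torsion-free. This projective space has dimension
\[r+\dim\Hom(\s A,\s T),\qquad\text{where }r=\kappa-\chi-1+t\geq2 .\]
Note that $r+\dim B_t\leq2k-\kappa$.

Let $s$ be the number of points of the cycle of $\eta$ that lie on $\Gamma$, counted with multiplicity. Having $s$ points on a fixed curve imposes at least $s$ conditions on $\eta$. Comparing Euler characteristics on $\Gamma$, we find
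\[\dim\Hom(\s A,\s T)\leq\max\{0,2\chi-\kappa+s+1\}\leq\max\{0,s-2\}.\]
Call a pair $(\s T,\eta)$ \emph{negligible} in each of the following cases:
\begin{enumerate}
\item[(a)] $s\geq2$, or $\eta$ meets the singular locus of $\Gamma$;
\item[(b)] $\eta$ has at least $\kappa'-(\Gamma\cdot\Gamma')$ points on a special curve $\Gamma'\neq\Gamma$ with $\chi'\leq\chi$.
\end{enumerate}
The schemes $Z$ over negligible pairs have codimension $\geq n+3$. In case (a) the codimension is at least $\kappa+2$. In the remaining part of case (b) it is at least $\kappa+\kappa'-(\Gamma\cdot\Gamma')-\chi'-1$, and Lemma~\ref{special}(3) applies.

Stratify each $B_t$ into smooth translation-invariant pieces on which $s$ and negligibility are constant. Order their preimages in $\tilde Y$ first by the class of $\Gamma$, with $\chi$ increasing, then by decreasing $t$, and then by the stratification of $B_t$. This gives a filtration of $\tilde Y$ by closed subsets, and we take its image in $Y$.

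Let $B$ be a piece that is not negligible, and $W\subset\tilde Y$ its preimage. If $s=0$, then $W\to B$ is a $\PP^r$-bundle. If $s=1$, it is a $\PP^r$-bundle with one point removed from each fibre, namely the kernel of $\Ext^1(\s T,\s A)\to\Ext^1(\s T,L(-\Gamma))$. The codimension $c$ of $W$ is at least $\kappa+s$.

Any pair $(Z,\Gamma')\in\tilde Y$ satisfies $|Z\cap\Gamma'|\geq\kappa'$. If $(Z,\Gamma)\in W$ and $\Gamma'\neq\Gamma$, then $|Z\cap\Gamma'|\leq|\eta\cap\Gamma'|+(\Gamma\cdot\Gamma')$. Since (b) fails on $B$, the stratum $W$ therefore maps injectively and properly to the complement of the images of the earlier strata.

On $W$ the sheaves $\s A$ and $\s T$ are simple, with no nonzero maps between them. So \eqref{residual} filters $\Ext^1(L\otimes I_Z,L\otimes I_Z)=T_ZX^{[k]}\oplus H^1(\sO_X)$, with successive quotients
\[T_{W/B},\qquad\Ext^1(\s A,\s A)\oplus\Ext^1(\s T,\s T),\qquad\Omega_{W/B}.\]
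The tangent space of $B$ injects into the middle term. Thus $W$ is embedded in $X^{[k]}$. If $\s N$ is its normal bundle, then $\s N^*\oplus\sO^2$ is built from $T_{W/B}$ and the conormal bundle of $B$ in the product of the moduli spaces of $\s A$ and $\s T$.

The local cohomology sheaf $\s H^c_W(\sO)$ has an increasing filtration with quotients $\omega_W\otimes S^a\s N$. Put $\iota=n+2-c$. In view of the terms of $\s W_k$, it suffices to show that
\begin{equation}\label{goal}
H^q\big(W,\omega_W\otimes(S^iL^{[k]}\otimes S^a\s N^*)^*\big)=0\qquad\text{for }q\leq\iota,\ i\leq n,\ a\geq0 .
\end{equation}
We may assume $\iota\in\{0,1\}$. If $s=1$, then $\iota=0$ and $\epsilon=1$.

\smallskip\noindent\textit{Step 2: the bundles along translation orbits.}
Assume for now that $\chi\geq\epsilon$, so $\Gamma$ is ample. Let $B_0\subset B$ be the locus where the line bundle $\sO(\Gamma)$ is fixed. Translation gives a finite \'etale cover $X\times B_0\to B$. Pull $W$ back to this cover; doing so is injective on cohomology. It then suffices to prove \eqref{goal} on each fibre $F$ over $B_0$. For $q=1$ this uses base change, and in that case $F$ is complete.

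Let $\mu\colon X\times X\to X$ be the addition, and write $\Phi(\s M)=R\mathrm{pr}_{1*}(\mu^*L\otimes\mathrm{pr}_2^*\s M)$. We keep $(\s T,\eta)$ fixed and translate $L$ instead. Then $F$ is the bundle of lines $\pi\colon\PP(\s E)\to X$, minus a section if $s=1$, where
\[\s E=\Phi(\s M),\qquad\s M=\s Ext^1(\s T,I_\eta(-\Gamma)).\]
The universal form of \eqref{residual} has subsheaf $\mu^*L\otimes I_\eta(-\Gamma)$ and quotient $\sO(-1)\boxtimes\s T$.

We use two facts on semihomogeneous bundles \cite{Muk}. They are closed under tensor products, and a semihomogeneous bundle with anti-ample slope $c_1/\mathrm{rk}$ has cohomology only in degree $2$. Write $L'$ for any translate of $L$; these are the transforms under $\Phi$ of points. When $L-a\Gamma$ is ample, write $\s V_a$ for the transform of any line bundle of class $-a\Gamma$. It is semihomogeneous, of rank $d\det(1-a\gamma)$ and slope $1-(1-a\gamma)^{-1}$. So $L'$, $\s V_1$ and $\s V_2$ have slope $\geq-\beta$.

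If $s=0$, then $\s M$ contains $\sO_\Gamma(-\Gamma)$ with colength $t$. Hence $\s E$ is built from $L',\s V_1,\s V_2[1]$, and
\[c_1(\s E)=c_1(\s V_1)-c_1(\s V_2)+t=d\gamma-3\chi+t .\]
If $s=1$, the Chern class is the same. Moreover $\s M$ modulo its zero-dimensional torsion contains $\sO_\Gamma(-\Gamma-\Gamma')$, where $\Gamma'\neq\Gamma$ is a translate of $\Gamma$ through $\eta\cap\Gamma$. So $\s E$ is built from $L',\s V_2,\s V_3[1]$; here $L-3\Gamma$ is ample by Lemma~\ref{special}(4). In both cases, the pieces of $\s E$ with shift at most $\iota$ have slope $\geq-\beta$.

The bundle $L^{[k]}$ is the cone of $R\Gamma(L\otimes I_Z)\to V$. The conormal bundle of $B$ is trivial along an orbit, being the kernel of a surjection of trivial bundles on $X$. Therefore, on $F$,
\begin{align*}
L^{[k]}&\ \text{ is built from }\ \sO,\ L',\ \s V_1[1],\ \sO(-1),\ \sO(-1)[1],\\
\s N^*\oplus\sO^2&\ \text{ is built from }\ \sO,\ \sO[1],\ \s E(1).
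\end{align*}
Consequently $S^iL^{[k]}\otimes S^a\s N^*$ is a summand of a complex built from objects $\pi^*\s G(-b)[h]$, with $b\leq n$, $h\geq0$ and $\s G$ semihomogeneous. If $h\leq\iota$, then $\s G$ has slope $\geq(b-n)\beta$.

\smallskip\noindent\textit{Step 3: vanishing.}
Only the pieces with $h\leq\iota$ can contribute to \eqref{goal}. For these we must show that $H^q(F,\omega_F\otimes\pi^*\s G^*(b))=0$ for $q\leq\iota$. We may replace $F$ by $\PP(\s E)$: if they differ, then $\iota=0$ and the complement has codimension $r\geq2$.

If $b\leq r$, the direct images under $\pi$ vanish in degrees $<r$, and we are done. If $b>r$, the only direct image is the dual of $\s G\otimes S^{b-r-1}\s E\otimes\det\s E$. This bundle is a summand of a complex built from semihomogeneous bundles with nonnegative shifts. Those with shift at most $\iota$ have slope at least
\[c_1(\s E)-(n-r-1)\beta=d\gamma-3\chi-(\chi-\epsilon)\beta+t(1+\beta).\]
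This class is ample by Lemma~\ref{special}(4). So the dual has no cohomology in degrees $\leq\iota$, as required.

Finally, suppose that $\chi<\epsilon$. Then $n\leq r$. Take for $F$ a fibre of $W\to B$. As in Step 2, $L^{[k]}$ is built from nonnegative shifts of $\sO$ and $\sO(-1)$, and $\s N^*\oplus\sO^2$ from nonnegative shifts of $\sO$ and $\sO(1)$. Only the case $b\leq r$ occurs, and \eqref{goal} follows.
\end{proof}

\section{Low degree polarizations and syzygies}

The converse rests on the following nonvanishing statement.

\begin{theorem}\label{kummer}
Suppose that $X$ has Picard rank one, $n\geq4$, $3n-2\leq d\leq3n$ and $\kappa(L)>n$. Then $H^{n-1}(X^{[n]},\Lambda_n)\neq0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}, $(2)\Rightarrow(1)$]
Property $(N_p)$ implies $(p+1)$-very ampleness \cite[Theorem 1.1 and Remark 3.9]{EGHP}, so $\Sigma_k=\varnothing$ for $k\leq n$. Suppose $L\equiv A+B$. After translating $A$, $B$ and $L$, we may assume that $Z=A\cap B$ is finite and $L=\sO(A+B)$. The Koszul resolution of $I_Z$ shows that $H^1(L\otimes I_Z)$ surjects onto $H^2(\sO_X)$. Hence $\kappa(L)>n$.

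Suppose $d\leq3n$. Projective normality requires $\binom{d+1}2\geq4d$, so $d\geq7$. Lowering $p$, we may assume $3n-2\leq d\leq3n$ and $n\geq3$. For $d=7,8,9$ the ideal contains $0,4,9$ independent quadrics and $21,48,84$ independent cubics, so $(N_1)$ fails. Thus $n\geq4$. Since $(N_p)$ is an open condition, we may also assume that $X$ has Picard rank one.

Corollary~\ref{degrees} applies. It gives $Q^{-1}=0$, so $e$ is injective on every $C^0_k$. By Lemma~\ref{dimension} we have $\codim\Sigma_m>n$. So \eqref{compare} and \eqref{depth} give
\[\wedge^nV^*=C^0_0\hookrightarrow C^0_1\hookrightarrow\dots\hookrightarrow C^0_m\hookrightarrow D^0_m=\wedge^mV,\]
and all these maps are bijective. By \eqref{les} and Proposition~\ref{symmetry}, $Q^0_k=0$ for $1\leq k\leq n-1$. This means that $\partial\colon G^0_k\to U\otimes G^0_{k-1}$ is injective in that range. Since $G^0_1=K_{p,2}^*=0$, we get $G^0_{n-1}=0$, and hence $G^1_n=0$. By Proposition~\ref{model}(1), this contradicts Theorem~\ref{kummer}.
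\end{proof}

Let $K\subset X^{[n]}$ be the generalized Kummer variety, of dimension $2n-2$, with Beauville--Bogomolov form $q$. We use three results. The first two hold for any line bundle $\Lambda$ on any deformation of $K$.
\begin{enumerate}
\item[(K1)] $\chi(\Lambda)=n\binom{q(\Lambda)/2+n-1}{n-1}$ \cite{N}.
\item[(K2)] If $q(\Lambda,\omega)>0$ for some K\"ahler class $\omega$, then $H^i(\Lambda)=0$ for $i>n-1$. If $q(\Lambda,\omega)<0$ for some K\"ahler class, then $H^i(\Lambda)=0$ for $i<n-1$ \cite{Ve}.
\item[(K3)] Let $v=(1,0,-n)$ in the algebraic Mukai lattice. Then $\mathrm{NS}(K)\cong v^\perp$, with $L_n-x\delta$ corresponding to $(x,-L,xn)$. The movable cone is cut out of the positive cone by the hyperplanes $u^\perp$ with $u^2=0$ and $\langle u,v\rangle\in\{1,2\}$. It is divided into the ample cones of birational models by the walls $v_1^\perp$, where $v=v_1+v_2$, $v_i^2\geq0$ and $\langle v_1,v_2\rangle>0$. These models are Albanese fibres of moduli spaces of Bridgeland stable objects \cite{MYY,Y}.
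\end{enumerate}
Suppose that $v=v_1+v_2$ is the only decomposition on a wall, that the $v_i$ do not decompose further, and that $r=\langle v_1,v_2\rangle\geq3$. Then crossing the wall is the Mukai flop of the $\PP^{r-1}$-bundle of extensions between stable objects of classes $v_1$ and $v_2$; see \cite{AB,MYY}.

\begin{proof}[Proof of Theorem~\ref{kummer}]
Put $\Lambda=\Lambda_n|_K$. Under the \'etale cover $X\times K\to X^{[n]}$, the bundle $\Lambda_n$ pulls back to $L^n\boxtimes\Lambda$. So its $i$-th direct image under the sum map becomes $L^n\otimes H^i(K,\Lambda)$ after an isogeny. Such a bundle has no higher cohomology, and it has sections unless it is zero. It therefore suffices to prove that $H^{n-1}(K,\Lambda)\neq0$.

The class of $\Lambda$ is $z=(2,-L,2n)$, of square $2d-8n<0$. By (K1),
\begin{equation}\label{euler}
(-1)^{n-1}\chi(K,\Lambda)=n\binom{4n-d-1}{n-1}\geq n .
\end{equation}
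The class $\omega_0=L_n-\frac d{2n}\delta$ is orthogonal to $\Lambda$. It lies in the interior of the movable cone. Indeed, a vector $u=(a,c,b)$ as in (K3) with $a\neq0$ is orthogonal to $L_n-x\delta$ only if
\[x^2=\frac dn\Big(1-\frac{(an-b)^2}{(an+b)^2}\Big)\geq\frac{8d}{9n}>\Big(\frac d{2n}\Big)^2 .\]
Let $K^\mp$ be the birational model on which $\omega_0\pm\varepsilon\delta$ is ample, for small $\varepsilon>0$. Then $\Lambda$ pairs positively with an ample class on $K$ and on $K^-$, and negatively with one on $K^+$. We will show that
\begin{equation}\label{low}
H^i(K^-,\Lambda)=0\ \text{ for }i<n-3,\qquad h^{n-3}(K^-,\Lambda)<n .
\end{equation}

This suffices. Take very general small deformations of $(K,\Lambda)$ and $(K^-,\Lambda)$ with the same period. On them every curve class is proportional to $\Lambda$. By \cite{Bo}, both K\"ahler cones contain the part of the positive cone where $q(\Lambda,\cdot)>0$. By the Torelli theorem \cite[Theorem 1.3]{Ma}, the two deformations are the same pair $(K',\Lambda')$. It inherits \eqref{low} by semicontinuity, so (K2) and \eqref{euler} give $H^{n-1}(K',\Lambda')\neq0$. By semicontinuity again, $H^{n-1}(K,\Lambda)\neq0$.

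To prove \eqref{low}, write $L\equiv\lambda H$ with $H$ primitive and $(H^2)=2g$. If $\lambda\geq5$, then $\kappa(L)\leq2(\lambda-1)g<d/3\leq n$. So $\lambda\leq4$. A wall through $\omega_0$ comes from a decomposition of $v$ in the saturation $\mathcal H$ of $\mathbb Zv+\mathbb Zz$. This lattice has the basis $v$, $(0,-L,4n)/\gcd(\lambda,4n)$.

\smallskip\noindent\textit{Case 1: $\lambda\leq2$.}
All products of $v$ with elements of $\mathcal H$ are divisible by $v^2=2n$. So there is no wall through $\omega_0$, and $K^-=K^+$. Then \eqref{low} follows from (K2).

\smallskip
In the other two cases we will find a Mukai flop of a $\PP^{r-1}$-bundle $P\to B$, with $\Lambda$ of degree $-b=-\langle z,v_2\rangle$ on the lines in its fibres. Let $E$ be the exceptional divisor of the common blow-up. The bundle $\Lambda$ on $K^+$ pulls back to $\Lambda(-bE)$, which has no cohomology in degrees $<n-1$ by (K2). The quotient $\Lambda/\Lambda(-bE)$ is built from the sheaves $\Lambda(-iE)|_E$ with $0\leq i<b$. The fibres of $E\to B$ are divisors of type $(1,1)$ in $\PP^{r-1}\times\PP^{r-1}$, and on them these sheaves restrict to $\sO(i-b,i)$.

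\smallskip\noindent\textit{Case 2: $\lambda=4$.}
Here $16g/3\leq n<\kappa(L)=6g$. The lattice $\mathcal H$ has the basis $v_1=(1,-H,0)$, $v_2=(0,H,-n)$, with $v_i^2=2g$ and $r=n-2g$. A proper summand of $v$ has the form $av_1+(1-a)v_2$. Its square $2g-2a(a-1)(n-4g)$ is negative unless $a\in\{0,1\}$. So we have a Mukai flop, with $b=2n-8g$ and $0<b<r$. All the bundles $\sO(i-b,i)$ are then acyclic on the fibres, and \eqref{low} follows.

\smallskip\noindent\textit{Case 3: $\lambda=3$.}
Here $n=3g$ and $g\geq2$. The lattice $\mathcal H$ has the basis $v_1=(1,-H,g)$, $v_2=(0,H,-4g)$, and $(av_1+cv_2)^2=2gc(2a+c)$. So $v=v_1+v_2$ is again the only decomposition, and $b=r=2g$. Only $i=0$ and $i=1$ contribute. They give $R\Gamma(B,\s M)[-r+1]$ and $R\Gamma(B,\s M)[-r+2]$, where $\Lambda|_P=\omega_{P/B}\otimes\s M$. As $r-2+g-1=n-3$, it suffices to show that
\begin{equation}\label{base}
H^i(B,\s M)=0\ \text{ for }i<g-1,\qquad h^{g-1}(B,\s M)\leq g .
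\end{equation}

The variety $B$ parametrizes pairs $(E_1,E_2)$ of classes $v_1,v_2$. The map to $E_1$ is an isotrivial fibration over $\Pic^0(X)$. Its fibre is the Albanese fibre $K(v_2)$, of dimension $2g-2$. On $K(v_2)$, the factor $\det\Ext^1(E_2,E_1)$ coming from $\omega_{P/B}$ contributes $-v_1$, so $\s M$ has class $z-v_1=v_1-v_2$. This class has square $-2g$, and it is orthogonal to the ample class induced by $\omega_0$. By (K1) and (K2), the cohomology of $\s M|_{K(v_2)}$ is concentrated in degree $g-1$ and has dimension $g$. (For $g=2$ the fibre is a K3 surface on which $\s M$ has self-intersection $-8$, with the same conclusion.)

The fibration is trivialized by the orbits obtained by twisting $E_2$ by $\Pic^0(X)$ and translating back into $K$. We claim that $\s M$ is numerically trivial on these orbits. Its class there depends only on the Mukai vectors. So we may compute it with $E_2=\sO_\Gamma(-Z)$, for a smooth curve $\Gamma\equiv H$ and $Z\in\Gamma^{(n)}$. On $\Gamma^{(n)}$, the bundle $\Lambda_n\otimes\omega_{\Gamma^{(n)}}^{-1}$ has class $2H_n-\delta$. This is the pullback of the theta class of $\Pic^n(\Gamma)$, because $\deg(2H|_\Gamma)=n+g(\Gamma)-1$. Translating $Z$ into $K$ subtracts $\frac1n$ times the pullback of $L$ by the sum map. Parametrize the twists by $x\mapsto t_x^*H\otimes H^{-1}$. Then the theta class pulls back to $gH$, and the sum of $Z$ moves by $\pm gx$. So the class in question is $gH-\frac{g^2}nL=0$, as claimed.

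Thus $\s M$ has a single nonzero direct image on $\Pic^0(X)$, in degree $g-1$. After an isogeny it is a sum of $g$ numerically trivial line bundles. This gives \eqref{base} and completes the proof.
\end{proof}

\end{document}
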